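\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\gr}{\mathsf{gr}}
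\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Kazama--Suzuki cosets and Witten classes of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every parabolic subalgebra of $\fsl_N$ and every positive integer level, we construct a cohomological field theory in all genera from the twisted Kazama--Suzuki coset. Its classes are Hermitian squares of holomorphic forms. For the cosets $SU(m+1)/U(m)$ we prove that it gives the Givental--Teleman classes of the Grassmannian Landau--Ginzburg model, which is the correspondence of Lerche, Vafa, and Warner in all genera.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $qr$-ELSV formula proved in~\cite{DKPS} involves the total Chern class of Chiodo's complex on the space of $r$-th roots. Its older relative is Witten's $r$-spin class, a virtual top Chern class of such a complex, which Witten found by coupling the $\mathcal N=2$ coset $SU(2)/U(1)$ to topological gravity~\cite{Wit92}. The same reasoning predicts a class for each Kazama--Suzuki coset $G/L$. The constructions of~\cite{PV01,FJR13} do not provide it, as they start from a superpotential with an abelian symmetry group. We construct these classes in type $A$ directly from conformal blocks, and we compute them in all genera for $SU(m+1)/U(m)$. The definitions and the statements are collected in this introduction.

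\subsection{Cohomological field theories}

\subsubsection{Pure theories}
A \emph{cohomological field theory with unit} (CohFT) consists of a vector space $H$ with a non-degenerate symmetric form $(\cdot,\cdot)$, a vector $\one\in H$, and $S_n$-equivariant maps $\Omega_{g,n}\colon H^{\otimes n}\to H^*(\oM_{g,n},\C)$. The pull-back of $\Omega$ under a gluing map is obtained by inserting the inverse of the form at the node. Moreover, $\Omega_{g,n+1}(\dots,\one)=\pi^*\Omega_{g,n}(\dots)$ and $\Omega_{0,3}(\one,v,w)=(v,w)$.

We call $\Omega$ \emph{pure of dimension $\hat c$} if $H$ has a basis $\{e_a\}$ with rational \emph{charges} $q(a)$, containing $\one$ with charge $0$, such that $\Omega_{g,n}(e_{a_1},\dots,e_{a_n})$ has complex degree
\begin{equation}\label{eq:D}
D=\hat c\,(g-1)+\sum_{i=1}^n q(a_i).
\end{equation}
The \emph{grading operator} is $\gr\, e_a=(q(a)-\hat c/2)\,e_a$.

\subsubsection{Reconstruction}
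Let $x$ be a basis vector of charge $q<1$. The \emph{shifted theory}
\begin{equation}\label{eq:shift}
\Omega^t_{g,n}(v_1,\dots,v_n)=\sum_{p\geq0}\frac{t^p}{p!}\,\pi_*\Omega_{g,n+p}(v_1,\dots,v_n,x,\dots,x)
\end{equation}
is again a CohFT. Its $p$-th term has degree $D-p(1-q)$, so the sum is finite. Let $A_t$ be its Frobenius algebra, $\omega$ the corresponding topological field theory, and $\xi$ the operator of multiplication by $(1-q)tx$ in $A_t$. We write $R.\omega$ for the unit-preserving Givental action, with the conventions of~\cite{PPZ15}.

\begin{theorem}[Teleman \cite{Tel12}, see also \cite{PPZ15}]\label{thm:Teleman}
If $A_t$ is semisimple, then the recursion
\begin{equation}\label{eq:R}
R_0=1,\qquad [R_{j+1},\xi]=(j+\gr)R_j
\end{equation}
has a unique solution $R=\sum R_jz^j$, and $\Omega^t=R.\omega$.
\end{theorem}

The eigenvalues of $\xi$ need not be simple. Indeed, the equation for $j=0$ forces the diagonal blocks of $\gr$ with respect to the eigenspaces of $\xi$ to vanish. The equations for $j$ and $j+1$ then determine the off-diagonal and the diagonal blocks of $R_{j+1}$, respectively.

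\subsubsection{Hermitian squares}
Root stacks of $\oM_{g,n}$ along the boundary are smooth and have the same rational cohomology as $\oM_{g,n}$. Let $\eta$ be a holomorphic $D$-form on such a stack with values in a unitary local system. By Hodge theory, $\eta$ is closed. If $\eta_a$ are its components in a local flat orthonormal frame, we put
\begin{equation}
|\eta|^2=(\sqrt{-1})^{D^2}\sum_a\eta_a\wedge\overline{\eta_a}.
\end{equation}

\begin{definition}
A \emph{Hermitian square} is a class in $H^{2D}(\oM_{g,n},\mathbb R)$ of the form $[\,|\eta|^2\,]$.
\end{definition}

Sums, products, and positive multiples of Hermitian squares are Hermitian squares. A Hermitian square has a non-negative integral over every $D$-dimensional subvariety.

\subsection{Kazama--Suzuki classes}

\subsubsection{Sectors}
Fix $N\geq2$ and $k\geq1$, and put $r=k+N$. Let $Q\subset P$ be the root and weight lattices of $\fsl_N$, with $\la\alpha,\alpha\ra=2$ for roots, and let $\rho$ be the Weyl vector. Fix a proper standard parabolic subalgebra $\fl\oplus\fn$. Let $\fz$ be the centre of $\fl$, let $Q_\fz=Q\cap\fz$, and let $\Delta(\fn)$ be the set of roots of $\fn$.

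\begin{definition}
A \emph{sector} is a weight $\mu\in P$, considered modulo $rQ_\fz$, such that $0<\la\mu,\alpha\ra<r$ for all positive roots $\alpha$ of $\fl$, and $\la\mu,\alpha\ra\notin r\Z$ for all $\alpha\in\Delta(\fn)$.
\end{definition}

The sectors form a finite set $\cA$ containing $\rho$. It has an involution $\mu^*=-w_0\mu$, where $w_0$ is the longest element of the Weyl group of $\fl$. With $\{\cdot\}$ the fractional part, we set
\begin{equation}\label{eq:charges}
q(\mu)=\sum_{\alpha\in\Delta(\fn)}\Big(\Big\{\frac{\la\mu,\alpha\ra}{r}\Big\}-\frac{\la\rho,\alpha\ra}{r}\Big),\qquad
\hat c=\sum_{\alpha\in\Delta(\fn)}\Big(1-\frac{2\la\rho,\alpha\ra}{r}\Big).
\end{equation}

\subsubsection{Relation to Chiodo's complexes}
Let $\mathcal L$ be an $r$-th root of $\omega_{\log}^{s}(-\sum a_ip_i)$, as in~\cite{Chi08,DKPS}. The rank of $-R^\bullet\pi_*\mathcal L$ is $(1-2s/r)(g-1)+\sum(a_i-s)/r$. For the charges~\eqref{eq:charges}, the degree~\eqref{eq:D} is the sum of these expressions over $\alpha\in\Delta(\fn)$, with $s$ the height of $\alpha$ and $a_i$ the remainder of $\la\mu_i,\alpha\ra$ modulo $r$. For $N=2$ this is the degree of Witten's class.

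\subsubsection{Existence}
Our first result is the following.

\begin{theorem}\label{thm:existence}
The twisted Kazama--Suzuki coset of $(\fsl_N,\fl)$ at level $k$ defines, by equations~\eqref{eq:eta} and~\eqref{eq:Omega} below, a CohFT $\Omega$ with basis $\{e_\mu\}_{\mu\in\cA}$ and unit $e_\rho$. It is pure with the charges and the dimension~\eqref{eq:charges}. The pairing $(e_\mu,e_\nu)$ is positive for $\nu=\mu^*$ and zero otherwise. Every class $\Omega_{g,n}(e_{\mu_1},\dots,e_{\mu_n})$ with $n\geq1$ is a Hermitian square.
\end{theorem}

\subsection{The Grassmannian Landau--Ginzburg model}

\subsubsection{Definition of the classes}
Let $N=m+1$ and $\fl=\mathfrak{gl}_m$, so that $r=m+k+1$ and $\hat c=mk/r$. Lerche, Vafa, and Warner~\cite{LVW89} predicted that this coset is the Landau--Ginzburg model of the power sum $x_1^r+\dots+x_m^r$, regarded as a polynomial in the elementary symmetric functions. If one adds a non-zero multiple of $x_1+\dots+x_m$, the Jacobi ring becomes the quantum cohomology of $\Gr(m,m+k)$, see~\cite{ST97}.

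Let therefore $\omega$ be the topological field theory of $QH^*(\Gr(m,m+k))$, with quantum parameter $1$ and the Poincar\'e pairing. Its Schubert basis $s_\lambda$ is indexed by the partitions with at most $m$ rows and at most $k$ columns. The Landau--Ginzburg model prescribes
\begin{equation}\label{eq:LGdata}
\xi=s_1*,\qquad \gr\, s_\lambda=\frac1r\Big(|\lambda|-\frac{mk}2\Big)s_\lambda .
\end{equation}
Note the factor $1/r$, which is absent in the Gromov--Witten theory of the Grassmannian. With $R$ the solution of~\eqref{eq:R} for these data, we define
\begin{equation}
\mathsf W^{m,r}_{g,n}(\lambda_1,\dots,\lambda_n)=\big[(R.\omega)_{g,n}(s_{\lambda_1},\dots,s_{\lambda_n})\big]_{D},\qquad D=\frac{mk(g-1)+\sum|\lambda_i|}{r},
\end{equation}
where $[\,\cdot\,]_D$ is the part of degree $D$. This is an explicit tautological class, given by a sum over stable graphs. For $m=1$ it is a positive multiple of Witten's class by~\cite{PPZ15}. Our subject is the case of higher rank, where the singularity in general has moduli and $\hat c$ is unbounded.

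\subsubsection{The correspondence}
Our second result identifies the two theories.

\begin{theorem}\label{thm:Grassmannian}
The recursion~\eqref{eq:R} for the data~\eqref{eq:LGdata} has a unique solution, and $R.\omega$ has no components of degree greater than $D$. The theory $\Omega$ of the coset $SU(m+1)/U(m)$ has a direct summand with a basis $\{\bar e_\lambda\}$, consisting of non-negative combinations of the $e_\mu$, such that
\begin{equation}\label{eq:main}
\mathsf W^{m,r}_{g,n}(\lambda_1,\dots,\lambda_n)=\gamma^{\,g-1}\epsilon^{D}\,\Omega_{g,n}(\bar e_{\lambda_1},\dots,\bar e_{\lambda_n})
\end{equation}
for constants $\gamma,\epsilon>0$ that depend only on $m$ and $r$.
\end{theorem}

The left hand side of~\eqref{eq:main} is a sum of terms of both signs. The two theorems together imply that it is positive.

\begin{corollary}
For $n\geq1$ the class $\mathsf W^{m,r}_{g,n}(\lambda_1,\dots,\lambda_n)$ is a Hermitian square. Its product with any nef divisor classes is non-negative on every subvariety of the appropriate dimension. In particular,
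\[
\int_{\oM_{g,n}}\mathsf W^{m,r}_{g,n}(\lambda_1,\dots,\lambda_n)\,\psi_1^{d_1}\cdots\psi_n^{d_n}\geq0 .
\]
\end{corollary}

Here we use that nef classes are limits of ample ones, and that the $\psi_i$ are nef.

\begin{remark}
By~\cite{DOSS14}, the integrals of $R.\omega$ against $\psi$-classes are computed by topological recursion on a local spectral curve. Theorem~\ref{thm:Grassmannian} thus shows that this recursion computes the amplitudes of the coset.
\end{remark}

\subsection{Earlier work}
The cosets are due to Kazama and Suzuki~\cite{KS89}, and the twist to Witten and to Eguchi and Yang~\cite{EY90}. The idea of producing forms on the moduli space by inserting supercurrents comes from topological string theory~\cite{DVV91,Wit92,BCOV94}. The description of the chiral primary states by Kostant's method is in~\cite{LVW89,HT91}, see also~\cite{Lan01}, so proposition~\ref{prop:Kostant} is not new. The chiral ring of $SU(m+1)/U(m)$ was predicted in~\cite{LVW89}. The method of recovering a pure theory from a semisimple shift is that of~\cite{PPZ15}. Inequalities for $r$-spin intersection numbers are studied in~\cite{Lor26}.

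What we add is the extension of the forms to the boundary, the proof that their squares satisfy the CohFT axioms for all these cosets, and the computation of the theory in higher rank. The general facts on conformal blocks that we need are quoted in section~\ref{sec:blocks}. The deepest one is the unitarity theorem of Andersen and Ueno~\cite{AU15}.

\subsection{Further remarks}
Several questions remain open. We identify $\Omega$ only for $\fl=\mathfrak{gl}_m$, and for the other parabolic subalgebras we do not know whether its classes are tautological. We restrict to type $A$ because the unitarity theorem is proved there. Finally, we do not obtain an ELSV formula for these classes. It would be interesting to explain their positivity by a count of covers, as~\cite{DKPS} does for certain integrals of Chiodo classes.

\section{The coset and its conformal blocks}

\subsection{The vertex algebras}
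Let $L(\lambda)$ be the integrable modules of $\widehat{\fsl}_N$ of level $k$. Let $F$ be the vertex superalgebra generated by odd fields $b_\alpha,c_\alpha$, $\alpha\in\Delta(\fn)$, of conformal weights $1$ and $0$, with $b_\alpha(z)c_\beta(w)\sim\delta_{\alpha\beta}/(z-w)$. The $b_\alpha$ transform under $\fl$ as $\fn$, and the $c_\alpha$ as $\fn^*$. The \emph{ghost number} is $1$ for $c_\alpha$ and $-1$ for $b_\alpha$. Put
\[
V=L(0)\otimes F,\qquad M_\lambda=L(\lambda)\otimes F .
\]
The diagonal currents of $\fl$ have level $r-N_j$ on each simple factor $\fsl_{N_j}$ of $\fl$, and level $r$ on $\fz$.

The algebra $L(0)$ contains the lattice vertex algebra of $\sqrt k\,Q$, see~\cite{DL93}, and $F$ is the lattice superalgebra of $\Z^{\Delta(\fn)}$. For $\beta\in Q_\fz$ the vector $(\sqrt k\beta,(\la\alpha,\beta\ra)_\alpha)$ has norm $r|\beta|^2$. Hence $V$ contains the vertex algebra $V_\Lambda$ of the even lattice $\Lambda=\sqrt r\,Q_\fz$. It is generated by the currents of $\fz$ and the spectral flows of the vacuum along $Q_\fz$, so it commutes with the currents of $[\fl,\fl]$. We obtain a subalgebra
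\[
B=V_\Lambda\otimes\bigotimes_jL_{r-N_j}(\fsl_{N_j})\subset V .
\]

Let $\rho_\fn$ be half the sum of $\Delta(\fn)$. We shift the standard conformal vector of $B$ by $-\frac1r\partial\rho_\fn$. Then $L_0^B$ acts on an $\hat\fl$-highest vector of weight $\mu-\rho$ by $(|\mu|^2-|\rho|^2)/2r$. Since $|\rho+r\beta|>|\rho|$ for $0\neq\beta\in Q$, the algebra $B$ is non-negatively graded with a one-dimensional space of weight zero. It is regular~\cite{DLM97,DM06}. Both $V$ and $B$ have central charge $\dim\fl-12|\rho|^2/r$. Put $K_j=L_j^V-L_j^B$.

We use the following part of the Kazama--Suzuki construction~\cite{KS89,Get93}, in its twisted form. The operators $K_j$ commute with $\hat\fl$. There is an odd primary field $G$ of $V$, of conformal weight $2$ and ghost number $-1$, which commutes with $\hat\fl$ and for which $G(z)G(w)$ is regular. If $\fn$ is abelian, then
\begin{equation}\label{eq:G}
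G=\sum_{\alpha\in\Delta(\fn)}f_\alpha b_\alpha,
\end{equation}
where $f_\alpha$ is the current of $L(0)$ of weight $-\alpha$. In general there is also a term cubic in the ghosts. A field that commutes with the conformal vector of $B$ commutes with $B$~\cite{FZ92}. Thus $G$ and the $K_j$ commute with all of $B$, and $K_jB=0$ for $j\geq-1$.

\subsection{States of weight zero}
For $\mu\in\cA$, let $B_\mu$ be the irreducible $B$-module containing an $\hat\fl$-highest vector of weight $\mu-\rho$. Distinct sectors give distinct modules, and the contragredient of $B_\mu$ is $B_{\mu^*}$. Let $\lambda(\mu)$ be the unique weight of level $k$ with $\mu\in S_N(\lambda(\mu)+\rho)+rQ$.

\begin{proposition}\label{prop:Kostant}
The operator $K_0$ is diagonalizable on $M_\lambda$ with non-negative rational eigenvalues. Its kernel is the direct sum of the $B_\mu$ with $\lambda(\mu)=\lambda$, each taken once. The kernel is annihilated by $K_j$ and $G_j$ for all $j\geq0$, where $G(z)=\sum G_jz^{-j-2}$.
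\end{proposition}

\begin{proof}
As $M_\lambda$ is completely reducible over $B$, it suffices to consider $\hat\fl$-highest weight vectors. Write the affine weight of such a vector as $\zeta-\hat\rho$, and let $\hat\lambda$ be the highest weight of $L(\lambda)$. The eigenvalue of $K_0$ is then
\[
\big(|\hat\lambda+\hat\rho|^2-|\zeta|^2\big)/2r .
\]
The creation operators of $F$ have weights $-\gamma$ for distinct positive real roots $\gamma$. So $e^\zeta$ occurs in
\begin{equation}\label{eq:char}
\operatorname{ch}L(\lambda)\cdot e^{\hat\rho}\prod_{\gamma>0\text{ real}}(1+e^{-\gamma}).
\end{equation}
This series is invariant under the affine Weyl group, and its highest term $e^{\hat\lambda+\hat\rho}$ has coefficient one. If $\zeta'$ is the dominant conjugate of $\zeta$, then
\[
|\hat\lambda+\hat\rho|^2-|\zeta|^2=\la\hat\lambda+\hat\rho-\zeta',\hat\lambda+\hat\rho+\zeta'\ra\geq0,
\]
with equality only for $\zeta'=\hat\lambda+\hat\rho$. In the case of equality the weight space is one-dimensional, and the finite part $\mu$ of $\zeta$ represents a sector with $\lambda(\mu)=\lambda$.

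Conversely, let $\mu$ represent such a sector, and let $\zeta=w(\hat\lambda+\hat\rho)$ have finite part $\mu$. The term $e^\zeta$ of~\eqref{eq:char} comes from the extremal vector of weight $w\hat\lambda$ and from the roots $\gamma>0$ with $\la\zeta,\gamma\ra<0$. None of these is a root of $\hat\fl$, so we get a vector of $M_\lambda$. It is $\hat\fl$-highest, since adding a positive root of $\hat\fl$ to $\zeta$ increases the norm. For later use we note that its ghost number is
\begin{equation}\label{eq:ghost}
-\sum_{\alpha\in\Delta(\fn)}\lfloor\la\mu,\alpha\ra/r\rfloor .
\end{equation}
This describes the kernel.

For $j>0$, the operators $K_j$ and $G_j$ lower the eigenvalue of $K_0$, so they kill the kernel. The operator $G_0$ preserves the one-dimensional weight spaces found above and changes the ghost number, so it kills the kernel too.
\end{proof}

We fix embeddings $B_\mu\subset M_{\lambda(\mu)}$. They are unique up to scalars, which we will adjust later.

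\subsection{Conformal blocks}\label{sec:blocks}
Let $X$ be $V$, $B$, or one of their tensor factors. Consider a smooth curve with marked points $p_1,\dots,p_n$, $n\geq1$, local coordinates at them, and irreducible $X$-modules $Y_1,\dots,Y_n$. We write $\VV_X(Y_1,\dots,Y_n)\subset(\bigotimes Y_i)^*$ for the space of conformal blocks. For a tensor product of algebras it is the tensor product of the spaces of the factors.

The next three facts are proved in~\cite{TUY89,AU07b} for affine algebras, in~\cite{AU07a} for the ghosts, and in~\cite{DGT24,Gui24} for rational $C_2$-cofinite algebras with a one-dimensional space of weight zero. The last two papers do not assume self-duality, so they apply to $B$. See~\cite{FBZ04} for the agreement of the definitions.

\begin{enumerate}
\item[(B1)] The blocks form holomorphic vector bundles of finite rank. The Virasoro action defines a projectively flat connection, whose projective term is proportional to the central charge $c_X$. For one pair $b,c$ the blocks form a line bundle $\LL$ of central charge $-2$, and they vanish unless the total ghost number is $1-g$.
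\item[(B2)] \emph{Propagation.} A block extends uniquely to the same curve with extra points carrying the vacuum module. Its values on fields at these points are meromorphic, and their expansions at the $p_i$ and on the diagonals are given by the vertex operators.
\item[(B3)] \emph{Sewing.} Let $C_t$ be obtained from a possibly disconnected curve $\tilde C$ by identifying coordinate discs via $zw=t$. For an irreducible module $Y$, take dual homogeneous bases $y_a$, $y^a$ of $Y$ and of its contragredient $Y'$. The series
\[
(\mathsf S\psi)(v)=\sum_a\pm\,\psi(v\otimes t^{L_0}y_a\otimes y^a),
\]
with Koszul signs, converges for small $t\neq0$. It gives an isomorphism from $\bigoplus_Y\VV_X(\dots,Y,Y')$ on $\tilde C$ to $\VV_X(\dots)$ on $C_t$. For $X=V$, the sum runs over the modules $M_\lambda$.
\end{enumerate}
By (B2) we may always add vacuum points, so that each component of $\tilde C$ has a marked point that is not sewn. By the uniqueness in (B2), sewing commutes with propagation at points outside the neck.

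The \emph{normalized} bundle $\widetilde\VV_X=\VV_X\otimes\LL^{c_X/2}$ is defined locally, up to constant phases, and it is flat. Propagation and sewing are flat maps of normalized bundles. For deformations of $\tilde C$ this holds because the connection is given by Virasoro operators at the points that are not sewn. For the variable $t$ it is part of the cited sewing theorems. In both cases the scalar terms cancel against those of $\LL^{c_X/2}$.

\subsection{Unitary structures}

\begin{proposition}\label{prop:unitary}
For $X=V$ and $X=B$, the bundles $\widetilde\VV_X$ have flat positive definite Hermitian metrics, invariant under isomorphisms of curves and multiplicative for disjoint unions, with the following property. The summands in \textup{(B3)} are orthogonal, and on the summand $Y$ the map $\mathsf S$ multiplies squared norms by a constant $a_Y>0$ that depends only on $Y$.
\end{proposition}

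\begin{proof}
We treat the tensor factors separately. The normalized bundle of $F$ is trivial. For an affine algebra of type $A$, the normalized bundles with the sewing maps form the modular functor of~\cite{AU07b}. By~\cite[theorem~1.1]{AU15} it is isomorphic to the skein-theoretic Witten--Reshetikhin--Turaev modular functor. The latter is unitary in the stated sense~\cite{Tur94}, and we transport its metric, as in~\cite{AU15}.

It remains to treat $V_\Lambda$. Put $\varrho=\rho_\fn/\sqrt r\in\Lambda^*$. The irreducible modules are indexed by $\Lambda^*/\Lambda$, the vector $e^\gamma$ has conformal weight $|\gamma|^2/2+\la\varrho,\gamma\ra$, and it is dual to $e^{-\gamma-2\varrho}$.

On the sphere, we trivialize $\LL$ by the condition $\la c\ra=1$. The space of blocks is zero unless $\sum\gamma_i\in-2\varrho+\Lambda$, and then it is spanned by the correlator of the standard vertex operators. For $\sum\gamma_i=-2\varrho$, the value of this correlator on $\bigotimes e^{\gamma_i}$ is a phase times $\prod_{i<j}(p_i-p_j)^{\la\gamma_i,\gamma_j\ra}$. We declare it to be a unit vector.

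On an arbitrary surface, choose a pants decomposition. Sewing unit vectors gives a flat basis over the Teichm\"uller space, defined up to phases, and we declare it to be orthonormal. All the claims follow once this metric is independent of the decomposition. Any two decompositions are related by elementary moves on four-holed spheres and one-holed tori~\cite{HT80}. Since sewing is flat and associative, it suffices to consider these two surfaces.

On the four-holed sphere, sewing in any channel is a composition of vertex operators. It gives the unit vector described above, up to a phase.

On the one-holed torus, the external module must be $V_\Lambda$, and the sewn basis consists of the trace functions of the modules $\gamma+\Lambda$. They vanish on vectors of non-zero lattice charge. The passage to the flat coordinate of the torus adds $\varrho$ to the zero mode of the current, and $L_0-c_X/24$ acts on $e^\gamma$ by $|\gamma+\varrho|^2/2-\operatorname{rk}\Lambda/24$. So, after multiplication by $t^{-c_X/24}$, these are the trace functions of the modules $\gamma+\varrho+\Lambda$ of the unshifted lattice algebra. They transform under $\tau\mapsto-1/\tau$ by the finite Fourier transform of $\Lambda^*/\Lambda$, which is unitary. The factor $t^{-c_X/24}$ is supplied by $\LL^{c_X/2}$. Indeed, the sewn ghost block is $t^{-1/12}$ times a block that is modular invariant up to a phase, whose value on $bc$ is the square of the Dedekind function.
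\end{proof}

\section{Construction of the classes via sewing}

\subsection{The holomorphic forms}
Let $\vec\mu=(\mu_1,\dots,\mu_n)$ be sectors, $n\geq1$, and put
\begin{equation}
\cU_g(\vec\mu)=\operatorname{Hom}\big(\VV_V(M_{\lambda(\mu_1)},\dots,M_{\lambda(\mu_n)}),\ \VV_B(B_{\mu_1},\dots,B_{\mu_n})\big).
\end{equation}
The central charges of $V$ and $B$ agree, so we may replace both bundles by the normalized ones. Thus $\cU_g(\vec\mu)$ is flat, and proposition~\ref{prop:unitary} gives it a flat Hilbert--Schmidt metric. The eigenvalues of $L_0$ on $B_\mu$ and on $M_{\lambda(\mu)}$ agree modulo $\Z$, so the monodromy under rotation of a local coordinate is trivial. Hence $\cU_g(\vec\mu)$ is a unitary local system on $\mathcal M_{g,n}$.

For a block $\psi$ of $V$, a vector $v\in\bigotimes B_{\mu_i}$, and points $x_1,\dots,x_d$ of the curve, define
\begin{equation}\label{eq:eta}
\eta_g(\vec\mu)(x_1,\dots,x_d)\colon\quad\psi\longmapsto\Big(v\mapsto\psi\big(G(x_1)\cdots G(x_d)\,v\big)\Big).
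\end{equation}

\begin{lemma}\label{lem:form}
Expression~\eqref{eq:eta} vanishes unless $d$ equals the number $D$ of~\eqref{eq:D}. For $d=D$ it is a holomorphic $D$-form on $\mathcal M_{g,n}$ with values in $\cU_g(\vec\mu)$.
\end{lemma}

\begin{proof}
Let $J$ act on a vector of weight $\nu$ by its ghost number plus $2\la\rho_\fn,\nu\ra/r$. Then $J$ vanishes on $B$, and it equals $-1$ on $G$. By~\eqref{eq:ghost} it equals $q(\mu)$ on $B_\mu$. A block of $V$ vanishes unless the total weight of the affine factor is zero and each ghost pair has total number $1-g$. In that case the total value of $J$ is $(1-g)\hat c$. This gives $d=D$.

As $K_jB=0$ for $j\geq0$, changes of coordinates act on $B\subset V$ in the same way for both conformal structures. Therefore a block of $V$ restricts to a block of $B$ on any $B$-submodules. The vector $G$ generates a copy of the vacuum module of $B$. By (B2), the functional in~\eqref{eq:eta} is thus a block of $B$ on the $n$-pointed curve. The resulting element of $\cU_g(\vec\mu)$ does not depend on the coordinates at the $p_i$, because $K_jB_{\mu_i}=0$ for $j\geq0$.

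The field $G$ is odd and primary of weight $2$, with a regular operator product. So~\eqref{eq:eta} is a quadratic differential in each $x_j$, antisymmetric, and without poles on the diagonals. By proposition~\ref{prop:Kostant}, its poles at the $p_i$ are at most simple. It therefore lies in the $D$-th exterior power of $H^0(C,\omega_C^{2}(\sum p_i))$, which is the cotangent space of $\mathcal M_{g,n}$.
\end{proof}

We put $\eta_g(\vec\mu)=0$ if $D$ is not a non-negative integer.

\subsection{Behaviour at the boundary}
Near a general point of a boundary divisor, (B3) presents the elements of $\cU_g(\vec\mu)$ as block matrices. The columns are indexed by the modules $M_\lambda$ at the node, and the rows by the irreducible $B$-modules $Y$. We write $\tilde\eta(\vec\mu,\nu,\nu^*)$ for the form of the normalized curve. For a separating node, this is the exterior product of the forms of the two components.

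\begin{proposition}\label{prop:boundary}
The local system $\cU_g(\vec\mu)$ extends to a root stack of $\oM_{g,n}$, and $\eta_g(\vec\mu)$ extends to a holomorphic form there. The pull-back of its entry $(Y,M_\lambda)$ to the boundary divisor is $\varepsilon_\nu\,\tilde\eta(\vec\mu,\nu,\nu^*)$ if $Y=B_\nu$ for a sector $\nu$ with $\lambda(\nu)=\lambda$, and it is zero otherwise. Here $|\varepsilon_\nu|>0$ depends only on $\nu$.
\end{proposition}

\begin{proof}
All conformal weights are rational, so by (B3) the monodromies around the boundary divisors have finite order. Hence the local system extends after taking a root $t=s^M$ of sufficiently divisible order along each of them. By Hartogs' theorem, it suffices to extend $\eta$ at the general points of the boundary divisors. There the moduli of $\tilde C$ and the sewing parameter $t$ are local coordinates.

Write $M_\lambda=\bigoplus_YY\otimes N_Y$, where $K_0$ acts on the multiplicity spaces $N_Y$. The pairing of $M_\lambda$ with its contragredient is $B$-invariant, since $L_0$ and $L_1$ act on $B$ in the same way for both conformal structures. Also, $t^{L_0^V}=t^{L_0^B}t^{K_0}$. For a block $\psi$ in the column $M_\lambda$ and points $x_j$ outside the neck, we get
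\begin{equation}\label{eq:expansion}
\eta(\mathsf S\psi)=\sum_Y\mathsf S\Big(\sum_{h\geq0}t^h\,\eta_{Y,h}(\psi)\Big).
\end{equation}
Here $\eta_{Y,h}(\psi)$ is a block of $B$ on $\tilde C$ with $Y$ and $Y'$ at the two branches. It is obtained from $\psi(G(x_1)\cdots G(x_D)\,\cdot\,)$ by contracting dual bases of the $h$-eigenspace of $K_0$ in $N_Y$. The inequality $h\geq0$ is proposition~\ref{prop:Kostant}.

Equation~\eqref{eq:expansion} is an identity of formal series. Its left hand side converges, and the sewn blocks of $B$ form a convergent basis. By Cramer's rule, the inner series converge as well.

The logarithmic cotangent bundle of $\oM_{g,n}$ has the fibre $H^0(C,\omega_C^2(\sum p_i))$. Evaluation at sufficiently many points outside the neck is injective on each fibre, including the nodal one. So the entries of $\eta$ in flat frames are logarithmic forms in $s$. The terms with $h>0$ are divisible by $s$. They are therefore holomorphic, and they pull back to zero on $\{s=0\}$.

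By proposition~\ref{prop:Kostant}, a term with $h=0$ occurs only for $Y=B_\nu$ with $\lambda(\nu)=\lambda$, and the eigenspace is then a line. This term is $\varepsilon_\nu\tilde\eta(\vec\mu,\nu,\nu^*)$. Up to sign, the constant $\varepsilon_\nu$ compares the pairing of $B_\nu$ and $B_{\nu^*}$ with the one induced by the chosen embeddings. For a separating node, lemma~\ref{lem:form} determines how many of the $x_j$ lie on each component, which gives the exterior product. By the same lemma, $\tilde\eta$ has at most simple poles at the two branches. The residue along the divisor is given by the double poles at the node, so it vanishes. This term is thus holomorphic, and its pull-back is as stated.
\end{proof}

\subsection{The axioms}
We define
\begin{equation}\label{eq:Omega}
\Omega_{g,n}(e_{\mu_1},\dots,e_{\mu_n})=\big[\,|\eta_g(\vec\mu)|^2\,\big]\in H^{2D}(\oM_{g,n},\mathbb R).
\end{equation}
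Multiplying the embedding of $B_\mu$ by a scalar $a$ has the effect of multiplying $e_\mu$ by $|a|^2$.

\begin{proof}[Proof of theorem~\ref{thm:existence}]
The classes are Hermitian squares of the right degree by construction. They are $S_n$-equivariant, because a permutation of the points changes $\eta$ at most by a sign.

By propositions~\ref{prop:unitary} and~\ref{prop:boundary}, the pull-back of $|\eta_g(\vec\mu)|^2$ to a boundary divisor is
\[
\sum_{\nu\in\cA}w_\nu\,|\tilde\eta(\vec\mu,\nu,\nu^*)|^2,\qquad w_\nu=|\varepsilon_\nu|^2\,a_{B_\nu}/a_{M_{\lambda(\nu)}}>0 .
\]
Since $|\eta_1\wedge\eta_2|^2=|\eta_1|^2\wedge|\eta_2|^2$, both gluing axioms hold with the bivector $\sum w_\nu\,e_\nu\otimes e_{\nu^*}$.

We have $B_\rho=B$, so propagation identifies $\eta_g(\vec\mu,\rho)$ with $\pi^*\eta_g(\vec\mu)$. Propagation near $p_1$ is the sewing of a three-pointed sphere to $p_1$. It therefore multiplies the metric of $\cU_g(\vec\mu)$ by a constant $a(\mu_1)$. Any other marked point could be used in place of $p_1$.

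The form $\eta_0(\rho,\mu,\mu^*)$ is non-zero, as it is given by the pairing of $B_\mu$ and $B_{\mu^*}$. Propagating on this sphere at two different points shows that $a(\mu)=a(\rho)$ for all $\mu$. We rescale $e_\rho$ so that this constant is $1$. Then $\Omega(\dots,e_\rho)=\pi^*\Omega(\dots)$.

The blocks of $B$ for $(\rho,\mu,\nu)$ on the sphere vanish unless $\nu=\mu^*$. Put $g_\mu=\Omega_{0,3}(e_\rho,e_\mu,e_{\mu^*})>0$. The gluing axiom for the splitting $(\rho,\mu\mid\rho,\mu^*)$ gives $g_\mu=g_\mu^2w_{\mu^*}$. As $g_\mu=g_{\mu^*}$, the bivector is symmetric, and it is inverse to the form $\Omega_{0,3}(e_\rho,\cdot,\cdot)$.

Finally, the case $n=0$ is added in the usual way, by $\Omega_{g,0}=\pi_*(\psi_1\Omega_{g,1}(e_\rho))/(2g-2)$.
\end{proof}

\section{Proof of the correspondence via the Pieri rule}

For the rest of the paper, $N=m+1$ and $\fl=\mathfrak{gl}_m$. We write weights as $(\theta_1,\dots,\theta_m,0)$. A sector is then a sequence of integers
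\[
\theta_1>\dots>\theta_m>\theta_1-r,\qquad\theta_i\notin r\Z,
\]
modulo adding $(m+1)r$ to all entries. We have $\rho=(m,\dots,1)$ and $q(\theta)=\sum\{\theta_i/r\}-m(m+1)/2r$.

A partition $\lambda$ in the $m\times k$ box gives the sector $\lambda+\rho$, of charge $|\lambda|/r$, and we denote its basis vector by $e_\lambda$. Put $x=e_{(1)}$. The rotation
\[
\sigma\theta=(\theta_m+r,\theta_1,\dots,\theta_{m-1})
\]
preserves the charges and generates a free action of $\Z/m(m+1)$ on $\cA$. Each orbit contains exactly one partition. Let $u$ be the basis vector of the sector $\sigma\rho$. As before, $A_t$ is the algebra of the shift by $tx$. Its structure constants are polynomials in $t$ with non-negative coefficients.

\subsection{Vanishing and non-vanishing of structure constants}

\begin{lemma}\label{lem:selection}
The following statements hold in $A_t$.
\begin{enumerate}
\item[(i)] The product $u*e_\theta$ is a multiple of $e_{\sigma\theta}$ and does not depend on $t$.
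\item[(ii)] The product $e_{(1^j)}*e_\theta$ does not depend on $t$, unless some $\theta_i\equiv-1\pmod r$.
\item[(iii)] At $t=0$, the product $x*e_\lambda$ is a combination of the $e_\nu$ with $\nu/\lambda$ a single box.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient of $t^pe_{\theta'}$ vanishes unless the corresponding space of blocks of $B$ is non-zero. By the fusion rules of $\fsl_m$ and of the lattice, fusion with the sector of the column $(1^j)$ increases $j$ distinct entries of $\theta$ by one. The module $B_{\sigma\rho}$ is a simple current, which acts by $\sigma$. This proves (iii).

In case (ii), $\theta'$ is thus obtained by increasing $j$ distinct entries of $\theta$ by one, and then making $p$ further unit steps. The class on $\oM_{0,3+p}$ must have degree $p$, which means that
\[
\sum_i\big(\lfloor\theta_i'/r\rfloor-\lfloor\theta_i/r\rfloor\big)=p .
\]
An entry that crosses $c\geq1$ multiples of $r$ moves by at least $(c-1)r+2$. It therefore uses at least $c$ of the $p$ further steps, and it uses more than $c$ unless $\theta_i\equiv-1$. This proves (ii).

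In case (i), $\theta'$ is obtained from $\sigma\theta$ by $p$ unit steps, and again there must be $p$ crossings. Each crossing takes at least two steps, so $p=0$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
The following structure constants are positive.
\begin{enumerate}
\item[(i)] The coefficient of $e_\nu$ in $x*e_\lambda$, for partitions with $\nu/\lambda$ a single box.
\item[(ii)] The coefficient of $\one$ in $u*e_{\sigma^{-1}\rho}$.
\item[(iii)] The coefficient of $t\,\one$ in $x*e_\theta$, for $\theta=(m,\dots,2,-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to find one non-zero value of~\eqref{eq:eta} on the sphere. Let $v_1,\dots,v_{m+1}$ be the standard basis of $\C^{m+1}$. We index the roots of $\fn$ by $i=1,\dots,m$, so that $f_iv_i=v_{m+1}$. The vectors below are those constructed in the proof of proposition~\ref{prop:Kostant}, or their images under $\fl$.

(i) The module of the partition $\lambda$ contains $S_\lambda\C^m\otimes1$, where $S_\lambda\C^m\subset S_\lambda\C^{m+1}\subset L(\lambda)$. The dual of the module of $\nu$ contains $(S_\nu\C^m)^*\otimes c_1\cdots c_m$. The affine block restricts to the Pieri map $S_\lambda\C^{m+1}\otimes\C^{m+1}\to S_\nu\C^{m+1}$. By functoriality, it maps $S_\lambda\C^m\otimes\C^m$ onto $S_\nu\C^m$. The ghost factor is $\prod_i\la c_i\ra\neq0$.

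(ii) The modules of $\sigma\rho$, $\sigma^{-1}\rho$, and $\rho^*$ contain
\[
v_m^k\otimes b_m,\qquad (v_m^*)^k\otimes c_m,\qquad 1\otimes c_1\cdots c_m,
\]
respectively. The affine factor is the pairing of $\operatorname{Sym}^k\C^{m+1}$ with its dual. The ghost factor is $\la b_m(p_1)c_m(p_2)c_m(p_3)\ra\prod_{i<m}\la c_i\ra$. Both are non-zero.

(iii) Here $D=1$. Take $v_m\otimes1$ at $p_1$ and at $p_2$, the vector $(v_1\wedge\dots\wedge v_{m-1})\otimes c_m\in B_\theta$ at $p_3$, and $1\otimes c_1\cdots c_m$ at $p_4$. The affine block is the determinant. Only the term $f_mb_m$ of~\eqref{eq:G} contributes. At a point $z$ it gives a non-zero multiple of
\[
\Big(\frac1{z-p_1}-\frac1{z-p_2}\Big)\Big(\frac1{z-p_3}-\frac1{z-p_4}\Big)dz^2 .
\]
So $\eta$ is a non-zero one-form, and the integral of $|\eta|^2$ over $\oM_{0,4}$ is positive.
\end{proof}

\subsection{The chiral ring}
The metrics of proposition~\ref{prop:unitary} are not explicit. Schur's lemma will nevertheless determine the structure constants.

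Suppose that $D=0$ for the sectors $\mu_1,\dots,\mu_n,\nu^*$ in genus zero, and put
\[
T(\mu_1,\dots,\mu_n;\nu)=\sqrt{w_\nu}\;\eta_0(\mu_1,\dots,\mu_n,\nu^*).
\]
This is a flat operator from blocks of $V$ to blocks of $B$. Its squared Hilbert--Schmidt norm is the coefficient of $e_\nu$ in $e_{\mu_1}\cdots e_{\mu_n}\in A_0$. If we rescale the sewing maps to be unitary, proposition~\ref{prop:boundary} reads
\begin{equation}\label{eq:T}
T(\mu_1,\dots,\mu_n;\nu)=\sum_{\tau\in\cA}T(\mu_1,\dots,\mu_j;\tau)\otimes T(\tau,\mu_{j+1},\dots,\mu_n;\nu),
\end{equation}
up to a phase in each term. Different terms take values in orthogonal summands. In the arguments of $T$ we write partitions for their sectors, and $\square$ for the partition $(1)$.

\begin{proposition}\label{prop:Pieri}
After a positive rescaling of the $e_\lambda$, the Pieri rule holds in $A_0$. That is, $e_{(1^j)}e_\lambda=\sum e_\nu$, where $\nu$ runs over the partitions in the box for which $\nu/\lambda$ is a vertical strip of size $j$.
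\end{proposition}

\begin{proof}
For $\nu/\lambda$ a single box, $T(\lambda,\square;\nu)$ is a non-zero map between lines, by lemma~\ref{lem:nonzero}. Let $w(\lambda,\nu)$ be its squared norm.

Suppose that boxes can be added to $\lambda$ in two different rows $i<i'$, giving $\lambda'$ and $\lambda''$, and let $\nu$ be obtained by adding both. The blocks of $V$ for $(\lambda,\square,\square,\nu^*)$ form a plane. In the sewing frame, $T=T(\lambda,\square,\square;\nu)$ satisfies
\[
T^*T=\operatorname{diag}\big(w(\lambda,\lambda')w(\lambda',\nu),\ w(\lambda,\lambda'')w(\lambda'',\nu)\big),
\]
by~\eqref{eq:T}. Since $T$ and the metrics are flat, $T^*T$ commutes with the monodromy.

Up to scalars, the monodromy is that of a Knizhnik--Zamolodchikov system on $\mathcal M_{0,4}$. The traceless parts of its residues have the eigenvalues $\pm1/r$, $\pm d/2r$, and $\pm d/2r$, where $d=\theta_i-\theta_{i'}$ for $\theta=\lambda+\rho$. If the monodromy were reducible, some sum of three such eigenvalues, one for each residue, would be an integer. This would force $d\equiv\pm1\pmod r$. But both boxes can be added, so $2\leq d\leq r-3$. Hence $T^*T$ is a scalar, and its two entries agree.

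Any two chains of partitions from $\emptyset$ to $\lambda$ are related by such exchanges. So the product of the $w$ along a chain depends only on $\lambda$. We can therefore rescale the $e_\lambda$, keeping $\one$ and $x$ fixed, so that all $w(\lambda,\nu)=1$. This is the Pieri rule for $j=1$.

Now let $j\geq2$. The vector $e_{(1^j)}$ occurs in $x^j$, and all structure constants are non-negative. So $e_{(1^j)}e_\lambda$ involves only partitions $\nu$ with $|\nu|=|\lambda|+j$. For such $\nu$, consider $T(\lambda,\square,\dots,\square;\nu)$ with $j$ boxes. Sewing the boxes to $\lambda$ one at a time gives an orthonormal basis of its source, indexed by the standard tableaux of shape $\nu/\lambda$. By~\eqref{eq:T}, this basis is mapped to an orthonormal set. Thus the operator is an isometric embedding. In the same way, $T(\square,\dots,\square;(1^j))$ is an isometric embedding of a line.

Apply~\eqref{eq:T} once more, this time sewing the $j$ boxes together first. Only partitions $\tau$ contribute, and they correspond to distinct summands of the source. Restricting to the summand $\tau=(1^j)$, we find that $T((1^j),\lambda;\nu)$ is an isometric embedding. Its squared Hilbert--Schmidt norm is then the dimension of its source. By the fusion rules of $\fsl_{m+1}$, this dimension is $1$ if $\nu/\lambda$ is a vertical strip, and $0$ otherwise.
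\end{proof}

\subsection{The shifted theory}
By lemmas~\ref{lem:selection}(i) and~\ref{lem:nonzero}(ii), the element $u$ is invertible, and $u*e_\theta$ is a positive multiple of $e_{\sigma\theta}$. We rescale $u$ so that $u^{m(m+1)}=\one$. The vectors $u^j*e_\lambda$ then form a basis, and
\[
A_t=\bigoplus_\chi A_{t,\chi},
\]
where $\chi$ runs over the $m(m+1)$-th roots of unity and $u$ acts on $A_{t,\chi}$ by $\chi$. This decomposition is orthogonal, independent of $t$, and preserved by $\gr$.

\begin{proposition}\label{prop:quantum}
There is a constant $C>0$ such that $A_{t,\chi}$ is isomorphic to $QH^*(\Gr(m,m+k))$ with quantum parameter $C\chi t$. The isomorphism sends the projection of $e_\lambda$ to $s_\lambda$.
\end{proposition}

\begin{proof}
We follow Buch's argument for the Grassmannian~\cite{Buc03}. The algebra $A_{t,\chi}$ is graded, with $\deg e_\lambda=|\lambda|$ and $\deg t=r-1=m+k$. At $t=0$ it is $H^*(\Gr(m,m+k))$, by proposition~\ref{prop:Pieri}.

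A classical product of fewer than $k$ columns involves only partitions with $\lambda_1<k$. For these, no entry of $\lambda+\rho$ is congruent to $-1$ modulo $r$. By lemma~\ref{lem:selection}(ii) and induction, products of at most $k$ columns do not depend on $t$. Hence the Giambelli determinant, which expresses $e_\lambda$ through the columns, remains valid in $A_{t,\chi}$.

Let $h_j$ be the complete symmetric functions, written as polynomials in the columns. For $k<j\leq k+m$ they vanish at $t=0$. For degree reasons, $h_j=0$ for $k<j<k+m$, and $h_{k+m}$ is a constant multiple of $t\,\one$. These are the defining relations of the quantum cohomology ring~\cite{ST97}, with quantum parameter a multiple of $t$. So this ring maps onto $A_{t,\chi}$, and the map is bijective by a count of dimensions. It sends $s_\lambda$ to $e_\lambda$ by the quantum Giambelli formula~\cite{Ber97}.

The quantum parameter is the coefficient of the unit in $s_1*s_{(k,1^{m-1})}$. The sector of $(k,1^{m-1})$ is $\sigma\theta$ for $\theta=(m,\dots,2,-1)$. In $x*e_\theta$, the only possible term of charge zero is a multiple of $\one$, by the fusion rules of the lattice. Its coefficient is a positive multiple of $t$, by lemma~\ref{lem:nonzero}(iii). Multiplying by $u$, we see that the quantum parameter is $C\chi t$ with $C>0$.
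\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:Grassmannian}]
Take $t=1/C$. The quantum cohomology of the Grassmannian is semisimple for any non-zero parameter, so $A_t$ is semisimple, and theorem~\ref{thm:Teleman} applies. The operators $\xi$ and $\gr$ preserve each $A_{t,\chi}$. By uniqueness, so does the $R$-matrix. Hence $\Omega^t$ is a direct sum over $\chi$. The same holds for $\Omega$, which is the part of $\Omega^t$ of degree $D$.

Consider the summand $\chi=1$. It has the basis
\[
\bar e_\lambda=\frac1{m(m+1)}\sum_ju^j*e_\lambda,
\]
whose elements are non-negative combinations of the $e_\mu$. The pairing on this summand is invariant and homogeneous, and the vectors $\bar e_\lambda$ pair non-negatively. It is therefore $\gamma$ times the Poincar\'e pairing for some $\gamma>0$. The topological field theory is $\gamma^{1-g}\omega$.

On this summand, $\gr$ is the operator in~\eqref{eq:LGdata}, and $\xi$ is $\epsilon\,s_1*$ with $\epsilon=(1-1/r)/C>0$. So the recursion for the data~\eqref{eq:LGdata} has a unique solution $R(z)$, and the $R$-matrix of the summand is $R(z/\epsilon)$. We conclude that
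\[
\Omega^t_{g,n}(\bar e_{\lambda_1},\dots,\bar e_{\lambda_n})=\gamma^{1-g}\sum_{d\geq0}\epsilon^{-d}\,\big[(R.\omega)_{g,n}(s_{\lambda_1},\dots,s_{\lambda_n})\big]_d .
\]
By~\eqref{eq:shift}, the left hand side has no terms of degree greater than $D$, and its term of degree $D$ is $\Omega_{g,n}(\bar e_{\lambda_1},\dots,\bar e_{\lambda_n})$. This proves the vanishing statement and equation~\eqref{eq:main}.
\end{proof}

\end{document}
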